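\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\spl}{\mathsf{Split}}
\DeclareMathOperator{\osc}{osc}

\title[Normal subgroups and directed loops]{On normal subgroups of hyperbolic groups\\ and directed loops:\\ joining, splitting and smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be an infinite normal subgroup of a hyperbolic group $\Gamma$. For any word metric on $\Gamma$, let $a_n$ be the number of elements of $\Lambda$ of length at most $n$, and let $\lambda$ be the exponential growth rate of $a_n$. When $\Gamma/\Lambda=\Z^d$, it is known that $a_n$ has order $n^{-d/2}\lambda^n$. Call a group small if it is virtually $\Z^d$ with $d\le2$. We prove that
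\begin{itemize}
\item $a_n\le Cn^{-3/2}\lambda^n$ for every $n$, whenever $\Gamma/\Lambda$ is not small;
\item the same bound holds for loops in any strongly connected weighted directed graph with a free cofinite action of a finitely generated group that is not small;
\item in particular, it holds for the return probabilities of every irreducible random walk on such a group, with no symmetry or moment assumption.
\end{itemize}
The exponent $3/2$ is optimal. The proof adapts the polygon joining method of Madras and Hammond.
\end{abstract}

\maketitle

\part{Introduction}

Grigorchuk and Cohen \cite{Gri,Coh} showed that the growth of a normal subgroup of a free group detects whether the quotient is amenable. The exponential growth rate has since been studied in all hyperbolic groups. This paper concerns the subexponential factor, and determines the best general upper bound on it.

\section{The models}

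Let $\Gamma$ be a hyperbolic group, with word length $|\cdot|$ given by a finite symmetric generating set. For an infinite normal subgroup $\Lambda$, put
$$
a_n=\#\{g\in\Lambda:|g|\le n\},\qquad \lambda=\limsup_n a_n^{1/n}.
$$
A group is {\em small} if it has a finite index subgroup $\Z^d$ with $d\in\{0,1,2\}$. We will count the elements of $\Lambda$ by means of loops in a directed graph.

\begin{definition}
Let a finitely generated group $H$ act freely on a set $V$ with finitely many orbits. An {\em $H$-periodic kernel} is an irreducible matrix $A:V\times V\to[0,\infty)$ with finite row sums such that $A(\gamma x,\gamma y)=A(x,y)$ for all $\gamma\in H$. We fix $o\in V$ and set $\rho=\limsup_nA^n(o,o)^{1/n}$.
\end{definition}

\section{Main results}

Coulon, Dal'Bo and Sambusetti \cite{CDS} proved that $\lambda$ equals the growth rate of $\Gamma$ exactly when $\Gamma/\Lambda$ is amenable. Together with work of Matsuzaki, Yabuki and Jaerisch \cite{MYJ}, this shows that $\sum a_n\lambda^{-n}<\infty$ for nonamenable quotients. For $\Gamma/\Lambda=\Z^d$, Cantrell and Sharp \cite{CS} found that $a_n$ has order $n^{-d/2}\lambda^n$. We know of no earlier bound on $a_n\lambda^{-n}$ by a negative power of $n$ for general quotients.

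\begin{theorem}\label{t.normal}
If $\Gamma/\Lambda$ is not small, then there is $C>0$ such that
$$
a_n\le Cn^{-3/2}\lambda^n\quad\text{for all }n\ge1.
$$
\end{theorem}

By \cite{CS}, the quotient $\Z^3$ attains this bound, and the quotients $\Z$ and $\Z^2$ violate it. We derive the theorem from the next one.

\begin{theorem}\label{t.kernel}
If $A$ is an $H$-periodic kernel and $H$ is not small, then there is $C>0$ such that $A^n(o,o)\le Cn^{-3/2}\rho^n$ for all $n\ge1$.
\end{theorem}

\begin{corollary}\label{c.walk}
Let $H$ be finitely generated and not small. Let $\mu$ be any probability measure whose support generates $H$ as a semigroup, and let $\rho=\limsup_n\mu^{*n}(e)^{1/n}$. Then $\mu^{*n}(e)\le Cn^{-3/2}\rho^n$.
\end{corollary}

In this generality, Guivarc'h \cite{Gui} proved that $\sum\mu^{*n}(e)\rho^{-n}<\infty$; see \cite[Theorem 7.8]{Woess}. The corollary gives the optimal rate in his theorem. Precise asymptotics are known for special classes of walks on hyperbolic groups and free products \cite{GL,Gou,DPT}. For simple random walk on transient transitive graphs, the rate $n^{-3/2}$ is a folklore conjecture recorded by Tang \cite{Tang}, who proved it for a class of nonunimodular graphs.

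The corollary includes the Cayley graph case of that conjecture, but our subject is the nonreversible problem, which is the one that Theorem~\ref{t.normal} requires. For a reversible kernel, $A^{2n}(o,o)\rho^{-2n}$ is decreasing by the spectral theorem, so a bound on average suffices. In general there is no spectral measure, $\rho$ need not be an operator norm, and the sequence need not be monotone. Most of our work is directed at these difficulties.

The central idea comes from self-avoiding polygons. Madras \cite{Madras} bounded their number by joining pairs in many ways. Hammond \cite{Hammond} gained a further power of $n$ by letting the two lengths vary and proving that the joining stays almost injective, because a polygon has few places at which it could have been joined. We prove counterparts of this sparsity for loops. Hammond's bound holds for a density one set of lengths, and he points out that his joining inequality allows spikes in the sequence. We remove spikes with a multiscale form of the second moment argument in Kesten's ratio theorem \cite{Kesten}.

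\medskip
\noindent{\bf The structure of the paper.}
Part~\ref{p.reduce} reduces Theorem~\ref{t.kernel} to three propositions. Part~\ref{p.join} proves them by loop joining. Part~\ref{p.normal} deduces Theorem~\ref{t.normal}.

\part{Bounds on loop weight: a reduction to three steps}\label{p.reduce}

\section{Some generalities}

\subsection{Notation}
Set
$$
T=A/\rho,\qquad u_n=T^n(o,o),\qquad v_n=(n+1)u_n,\qquad I(m)=\sum_{0\le k<m}v_k .
$$
The weight of a path is the product of the values of $T$ along its steps, and a loop is a closed path. Since $u_{n+m}\ge u_nu_m$, we have $u_n\le1$. By irreducibility, $T^n(x,y)$ is bounded in $n$ for each $x,y$. Fix a set $D\ni o$ of orbit representatives. Positive constants $c,C$ depend only on the kernel and may change between occurrences.

\subsection{The diagonal may be assumed positive}
Choose $k$ with $T^k(x,x)>0$ for all $x$, and consider paths of positive weight. If there is one from $x$ to $y$ of length $j$, there is one from $y$ to $x$ of length $-j$ modulo $k$: take any return path, and then go $k-1$ times around the resulting loop. So accessibility in a multiple of $k$ steps is an equivalence relation. It has at most $k$ classes, which $H$ permutes.

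The restriction of $T^k$ to the class of $o$ is thus a periodic kernel for a finite index subgroup of $H$, with growth rate one. Theorem~\ref{t.kernel} for this kernel bounds $u_n$ when $k$ divides $n$. For any other residue class on which $u$ is not zero, fix $j$ in the opposite class with $u_j>0$, and use $u_n\le u_{n+j}/u_j$.

We therefore assume that $T(x,x)>0$ for all $x$. Then, for each $x$ and $y$, we have $T^n(x,y)>0$ for all large $n$.

\subsection{Degenerate kernels}
Call $T$ {\em degenerate} if there is $h>0$ with $Th\le h$ such that $h(\gamma\,\cdot)/h$ is constant for each $\gamma\in H$. This distinction goes back to Guivarc'h, and the degenerate case is handled by the classical method of Nash and Varopoulos.

\begin{lemma}
Theorem~\ref{t.kernel} holds if $T$ is degenerate.
\end{lemma}
\noindent{\bf Proof.}
The kernel $T(x,y)h(y)/h(x)$ is $H$-periodic and substochastic. Increase its diagonal to obtain a stochastic periodic kernel $P$, so that $u_n\le P^n(o,o)$. Since the action is free, the stationary law of the induced chain on orbits lifts to an invariant measure $m$ for $P$. Norms below refer to $m$.

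By Gromov's theorem \cite{Gro}, balls of radius $r$ in $H$ have at least $cr^3$ elements. This implies the three-dimensional Nash inequality on $H$ \cite{VSC,Woess}. Applied on each orbit, with $S$ a finite generating set, it gives
$$
\|f\|_2^{10/3}\le C\,\mathcal E(f)\,\|f\|_1^{4/3},\qquad
\mathcal E(f)=\sum_{\gamma\in H,\,s\in S,\,x\in D}\big(f(\gamma sx)-f(\gamma x)\big)^2 .
$$
Take a power $R$ of $P$ with $R(x,sx)>0$ for $x\in D$ and $s\in S$. Then
$$
\|f\|_2^2-\|Rf\|_2^2=\tfrac12\sum_{x,y,y'}m(x)R(x,y)R(x,y')\big(f(y)-f(y')\big)^2\ge c\,\mathcal E(f).
$$
Hence $b_j=\|R^j1_o\|_2^2$ satisfies $b_j-b_{j+1}\ge cb_j^{5/3}$, and so $\|P^n1_o\|_2^2\le Cn^{-3/2}$. The same holds for the adjoint of $P$. The Cauchy--Schwarz inequality now gives $P^n(o,o)\le Cn^{-3/2}$. \qed

Until Part~\ref{p.normal}, we suppose that $T$ is not degenerate.

\section{Three steps to the proof of Theorem~\ref{t.kernel}}

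\subsection{The steps in outline}
We introduce each step with a heuristic, which plays no role in the proofs.

The quantity $v_n$ is the weight of loops of length $n$ with a marked time. Three such loops may be joined at a common vertex to form a loop with three marks. If this joining is almost injective, then $I(n)^3\le CnI(n)$.

\begin{proposition}[Step one]\label{p.one}
For $m\ge1$, $I(m)\le Cm^{1/2}$.
\end{proposition}

Next, join two long loops whose lengths are known to within $\sigma$. Two candidates for the junction should then differ by a marked loop shorter than $\sigma$, so that the ambiguity is about $I(\sigma)$.

\begin{proposition}[Step two]\label{p.two}
For integers $\ell\ge0$ and $\sigma\ge1$,
$$
\sum_{\ell\le k<\ell+\sigma}v_k\le CI(\sigma).
$$
\end{proposition}

Finally, loops of length about $\sigma$ may be joined to a long loop in many separate places. This should smooth the sequence $u$. Write
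$$
J(\sigma)=I(2\sigma)-I(\sigma),\qquad U(x)=\sup_{k\ge x}u_k,\qquad \nabla F(n)=F(n)-F(n-1).
$$

\begin{proposition}[Step three]\label{p.three}
There is an integer $\sigma_0$ with the following property. For each integer $\sigma\ge\sigma_0$, some probability vector $\pi_\sigma$ supported in $[0,7\sigma]$ satisfies
$$
\nabla^2(\pi_\sigma*u)(n)\ge-C\,\frac{I(\sigma)^2}{\sigma J(\sigma)^2}\cdot\frac{U(n/4)}{n}\qquad\text{for all }n\ge200\sigma .
$$
\end{proposition}

We will use step three to compare $u_n$ with an average over a window of width $\sigma\approx n^{1/2}I(\sigma)$. By step two, that average is at most $CI(\sigma)/(n\sigma)\approx n^{-3/2}$.

\subsection{Inferring Theorem~\ref{t.kernel} from the three propositions}
For $p\ge0$, let $m_p\in[1,\infty]$ be the least $m$ with $I(m)\ge2^{p-1}$, and put $r_p=2^{-p}m_p$. Note that $m_0=m_1=1$.

\begin{lemma}\label{l.scales}
Suppose that $m_q<\infty$.
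\begin{enumerate}
\item For $p\le q$, $c2^p\le r_p\le Cr_q$.
\item $\sum_{p\le q-2}m_{p+2}^2/m_p\le Cr_q^2$.
\item For $p<q$, some integer $s_p\in[\sigma_0,Cm_{p+1}]$ has $s_pJ(s_p)^2\ge cm_pI(s_p)^2$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} {\em (1).}
The first bound follows from Proposition~\ref{p.one}. Proposition~\ref{p.two} gives $v_k\le C$, so that $I(m_p)\le2^{p-1}+C$. It also gives $I(m_q)\le C(m_q/m_p)I(m_p)$, whence the second bound.

{\em (2).} Put $\bar r_p=\max_{j\le p}r_j$, which is comparable to $r_p$ by (1). The summand is at most $C2^p\bar r_{p+2}^2/\bar r_p$. If $\bar r_{p+2}\le2\bar r_p$, this is at most $C2^pr_q$, and such terms total at most $C2^qr_q\le Cr_q^2$. Otherwise it is at most $C\bar r_{p+2}^2\le C(\bar r_{p+2}^2-\bar r_p^2)$, and these bounds telescope.

{\em (3).} For $p$ above some constant, $m_p\ge\sigma_0$ and $I(m_{p+1})-I(m_p)\ge2^{p-2}$. Since $\sum_j2^{-j/2}<\infty$, some $s=2^jm_p<m_{p+1}$ with $j\ge0$ has $J(s)\ge c2^{-j/2}2^p$. As $I(s)<2^p$, we may take $s_p=s$. For the boundedly many other $p$, take $s_p=\sigma_0$, noting that $J(\sigma_0)>0$. \qed

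\medskip
\noindent{\bf Proof of Theorem~\ref{t.kernel}.}
We begin with an observation. If $\nabla^2F\ge-k$ on $[x-L,x+L]$ with $k\ge0$, and $\pi$ is a probability vector on $[0,L]$, then
\begin{equation}\label{e.convex}
F(x)\le\max\big\{(\pi*F)(x),(\pi*F)(x+L)\big\}+kL^2/2 .
\end{equation}
Indeed, the convex function $F(y)+k(y-x)^2/2$ is at least $F(x)$ throughout one of $[x-L,x]$ and $[x,x+L]$.

Let $\eps>0$ be small and $n\ge\eps^{-2}$. Constants below do not depend on $\eps$. Let $P$ be the least $p\ge0$ with $m_{p+2}>\eps n^{1/2}2^p$, which exists by Lemma~\ref{l.scales}(1). Put $\sigma=\lfloor\eps n^{1/2}2^P\rfloor$. Then
$$
c2^P\le r_{P+1}\le\eps n^{1/2},\qquad I(\sigma)<2^{P+1},\qquad \sigma+\sum_{p\le P}7s_p\le C\eps^2n .
$$
By the last bound, if $\eps$ is small enough, every index used below lies in $[n/2,2n]$ and exceeds each $200s_p$.

For $p\le P$, set $F_p=\pi_{s_p}*\cdots*\pi_{s_0}*u$. Let $F_{P+1}$ be the convolution of $F_P$ with the uniform law on $[0,\sigma)$. For $p\le P$, $F_p$ is an average of shifts of $\pi_{s_p}*u$. Proposition~\ref{p.three} and Lemma~\ref{l.scales}(3) thus give
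$$
\nabla^2F_p\ge-CU(n/8)/(nm_p).
$$
Since $u_{n+j}\ge u_1^ju_n$, we have $F_0(n+7s_0)\ge cu_n$. Starting from this point and applying (\ref{e.convex}) to $F_0,\dots,F_P$ in turn, we find $x$ with
$$
cu_n\le F_{P+1}(x)+\frac{CU(n/8)}{n}\Big(\sum_{p<P}\frac{m_{p+2}^2}{m_p}+\frac{\sigma^2}{m_P}\Big).
$$
The bracket is at most $C\eps^2n$ by Lemma~\ref{l.scales}. By Proposition~\ref{p.two}, $F_{P+1}(x)\le CI(\sigma)/(n\sigma)\le C\eps^{-1}n^{-3/2}$.

Fixing $\eps$ small enough, we obtain $U(x)\le C\eps^{-1}x^{-3/2}+U(x/8)/64$ for $x\ge\eps^{-2}$. Since $U\le1$ and $8^{3/2}<64$, iteration shows that $x^{3/2}U(x)$ is bounded. \qed

\part{Loop joining}\label{p.join}

\section{Joining where walks split}

Two loops may meet very often, in which case a junction between them is hard to locate. We will join loops only where the two outgoing paths, each conditioned on its destination, have noticeably different transition probabilities. Such junctions play the role of the global join plaquettes in \cite{Hammond}.

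\subsection{Splitting may be arranged at bounded cost}
For $\sigma\ge1$, let $\cH_\sigma$ be the set of $h:V\to(0,\infty)$ with $Th\le e^{1/\sigma}h$. Its elements satisfy
\begin{equation}\label{e.harnack}
h(x)\ge e^{-k}T^k(x,y)h(y).
\end{equation}
Write $\osc_Ef=\max_Ef-\min_Ef$.

\begin{lemma}\label{l.separate}
There are $\sigma_1\ge1$, $\eta>0$ and finite sets $D\subseteq E\subseteq V$ and $F\subseteq H$ such that, for any $h,h'\in\cH_{\sigma_1}$, some $\gamma\in F$ satisfies $\osc_E\log\big(h(\gamma^{-1}\cdot)/h'\big)\ge\eta$.
\end{lemma}
\noindent{\bf Proof.}
It suffices to treat $h'=h$ with $2\eta$ in place of $\eta$: by the triangle inequality, either $\gamma$ or the identity then works for a given $h'$. Suppose that no such constants and sets exist. Take finite sets $E_k\uparrow V$ and $F_k\uparrow H$. There are $h_k\in\cH_k$ with $h_k(o)=1$ and $\osc_{E_k}\log(h_k(\gamma^{-1}\cdot)/h_k)<1/k$ for all $\gamma\in F_k$. By (\ref{e.harnack}), a subsequence converges pointwise to some $h>0$. Fatou's lemma gives $Th\le h$, and each $h(\gamma^{-1}\cdot)/h$ is constant. So $T$ is degenerate, contrary to our assumption. \qed

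For $x\in\gamma D$, put $E_x=\gamma E$ and $F_x=\gamma F$.

\begin{definition}
Positive functions $h,h'$ {\em split at} $x$ if $\osc_{E_x}\log(h/h')\ge\eta$. We denote the indicator of this condition by $\spl(h,h';x)$.
\end{definition}

Fix $\kappa\ge1$ such that $T^\kappa(x,y)>0$ for all $x,y\in E\cup Fo$. Then
\begin{equation}\label{e.compare}
T^k(x,x)\le Cu_{k+2\kappa}\quad\text{and}\quad u_k\le CT^{k+2\kappa}(x,x)\qquad(x\in V,\ k\ge0).
\end{equation}
Fix also an integer $\sigma_0\ge\max\{\sigma_1,8\kappa/\eta,2\kappa\}$. From now on, $\sigma\ge\sigma_0$.

\begin{lemma}\label{l.supply}
Let $K$ be an $H$-invariant matrix whose columns lie in $\cH_\sigma$. For any $x,b\in V$ and $h'\in\cH_\sigma$, there is $\gamma\in F_x$ such that $K(\cdot,\gamma b)$ and $h'$ split at $x$. There are paths of length $\kappa$ and weight at least $c$ from $x$ to $\gamma o$ and from $\gamma o$ to $x$.
\end{lemma}
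\noindent{\bf Proof.}
Translate so that $x\in D$, and apply Lemma~\ref{l.separate} with $h=K(\cdot,b)$. The paths exist by the choice of $\kappa$. \qed

\subsection{Meetings at which walks split are few}
A sequence $(h_p)_{p\ge0}$ of positive functions is {\em regular} if
$$
Th_{p+1}\le h_p\quad\text{and}\quad e^{-1/\sigma}h_p\le h_{p+1}\le e^{1/\sigma}h_p .
$$
Each $h_p$ then lies in $\cH_\sigma$. Put $z=e^{-1/\sigma}$ and $G=\sum_{k\ge0}z^kT^k$. The columns of $G$ and of the matrix product $GG$ lie in $\cH_\sigma$. If $h\in\cH_\sigma$, then $(z^ph)_p$ is regular.

\begin{proposition}\label{p.few}
The following hold for all $x\in V$, with $C$ independent of $\sigma$.
\begin{enumerate}
\item For $h\in\cH_\sigma$ and $y\in V$, $G(x,y)h(y)\le Ch(x)$.
\item For $h,h'\in\cH_\sigma$,
$$
\sum_yG(x,y)^2h(y)h'(y)\,\spl(h,h';y)\le Ch(x)h'(x).
$$
\item For regular sequences $(h_p)$ and $(h'_p)$,
$$
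\sum_{|p-q|\le\sigma}\sum_yT^p(x,y)T^q(x,y)h_p(y)h'_p(y)\,\spl(h_p,h'_p;y)\le Ch_0(x)h'_0(x).
$$
\end{enumerate}
\end{proposition}
\noindent{\bf Proof.}
We use the Hellinger affinity of two conditioned walks. Given two regular sequences, put $f_p=(h_ph'_p)^{1/2}$. This sequence is regular by the Cauchy--Schwarz inequality. Fix $p$ and $y$, set $\alpha(w)=h_{p+\kappa}(w)/h_p(y)$, and define $\alpha'$ likewise. Both have sum at most one against $T^\kappa(y,\cdot)$, so
$$
1-\frac{T^\kappa f_{p+\kappa}(y)}{f_p(y)}\ge\frac12\sum_wT^\kappa(y,w)\big(\alpha(w)^{1/2}-\alpha'(w)^{1/2}\big)^2 .
$$
If $h_p$ and $h'_p$ split at $y$, then some $w\in E_y$ has
$$
|\log(\alpha(w)/\alpha'(w))|\ge\eta/2-2\kappa/\sigma\ge\eta/4 .
$$
Also $\alpha(w),\alpha'(w)\ge c$ by (\ref{e.harnack}). The sum over $w$ is then at least $c$. Thus $f_p\,\spl(h_p,h'_p;\cdot)\le C(f_p-T^\kappa f_{p+\kappa})$. Since $T^pf_p(x)$ decreases in $p$, telescoping yields
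\begin{equation}\label{e.telescope}
\sum_{p,y}T^p(x,y)f_p(y)\,\spl(h_p,h'_p;y)\le Cf_0(x).
\end{equation}

By Lemma~\ref{l.supply}, some $h,h'\in\cH_\sigma$ split at $x$. Apply (\ref{e.telescope}) to $(z^ph)$ and $(z^ph')$, keeping only $y=x$. This gives $G(x,x)\le C$. Letting $\sigma\to\infty$,
\begin{equation}\label{e.transient}
\sum_kT^k(x,x)\le C .
\end{equation}

For a set $W$ of times and $q\in W$, let $T_W^q(x,y)$ be the weight of length $q$ paths from $x$ whose first visit to $y$ at a time in $W$ occurs at time $q$. For regular $(f_q)$, the kernels $T(w,w')f_{q+1}(w')/f_q(w)$ define a sub-Markov chain. Its first visit events are disjoint, so
\begin{equation}\label{e.first}
\sum_{q\in W}T_W^q(x,y)f_q(y)\le f_0(x).
\end{equation}
Take $W$ to be all times and $f_q=z^qh$. Decomposing at the first visit and using (\ref{e.transient}) gives (1).

For (2), apply (1) to $(hh')^{1/2}\in\cH_\sigma$ to bound one factor $G(x,y)(hh')^{1/2}(y)$, and use (\ref{e.telescope}) for what remains.

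For (3), take $W=\{q:|q-p|\le\sigma\}$, on which $f_p\le ef_q$. By (\ref{e.transient}) and (\ref{e.first}), $\sum_{q\in W}T^q(x,y)f_p(y)\le Cf_0(x)$. Now use (\ref{e.telescope}). \qed

\section{Step one: joining three loops}

Set
$$
B=GG(o,o)=\sum_nv_nz^n,\qquad \Theta=GGG(o,o)=\sum_n\binom{n+2}{2}u_nz^n .
$$
We will show that $\Theta\ge cB^3$. This inequality is familiar from \cite{GL,Gou}, where it is derived for symmetric walks on hyperbolic groups from the thinness of triangles.

By (\ref{e.compare}), $cB\le GG(x,x)\le CB$ and $GGG(x,x)\le C\Theta$ for every $x$. Moreover, for $h\in\cH_\sigma$,
\begin{equation}\label{e.supply}
\sum_bG(x,b)G(b,x)\,\spl(G(\cdot,b),h;x)\ge cB .
\end{equation}
Indeed, the map $b\mapsto\gamma b$ provided by Lemma~\ref{l.supply} is at most $|F|$-to-one, and $G(x,\gamma b)G(\gamma b,x)\ge cG(o,b)G(b,o)$.

\begin{lemma}\label{l.cross}
For $h\in\cH_\sigma$ and $x\in V$, $\sum_yG(x,y)^2G(y,x)h(y)\le Ch(x)$.
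\end{lemma}
\noindent{\bf Proof.}
Apply Proposition~\ref{p.few}(2) with $h'=G(\cdot,b)$, and multiply by $G(b,x)$. By part (1), $G(b,x)\ge cG(b,y)G(y,x)$. Hence
\begin{multline*}
\sum_yG(x,y)^2G(y,x)h(y)\cdot G(y,b)G(b,y)\,\spl(G(\cdot,b),h;y)\\
\le Ch(x)G(x,b)G(b,x).
\end{multline*}
Sum over $b$, use (\ref{e.supply}) at $y$, and divide by $B$. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.one}.}
A {\em triangle} is a triple of paths $a\to b$, $b\to c$, $c\to a$, considered up to the action of $H$. Each step is weighted by $zT$. As the action is free, we may sum over triangles by placing any one marked vertex in $D$. In particular, their total weight is at most $C\Theta$.

A {\em junction} of a triangle is a triple of times, one on each side, at which all three sides occupy the same vertex $x$, with $G(\cdot,b)$ and $G(\cdot,c)$ splitting at $x$. Let $X$ count junctions, and let $\langle\cdot\rangle$ denote the weighted sum over triangles. By (\ref{e.supply}),
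$$
\langle X\rangle=\sum_{x\in D}\sum_{a,b,c}\spl\big(G(\cdot,b),G(\cdot,c);x\big)\prod_{w=a,b,c}G(w,x)G(x,w)\ge C^{-1}B^3 .
$$
To bound $\langle X^2\rangle$, consider two junctions, at $x$ and $y$. At the cost of a factor two, the one at $x$ comes no later on at least two sides.

If it comes no later on all three, the contribution is at most
\begin{multline*}
\sum_{x\in D}\sum_{a,b,c}G(a,x)G(b,x)G(c,x)\\
\times\sum_yG(x,y)^3G(y,a)G(y,b)G(y,c)\,\spl\big(G(\cdot,b),G(\cdot,c);y\big).
\end{multline*}
By Proposition~\ref{p.few}(1) and (2), the sum over $y$ is at most $CG(x,a)G(x,b)G(x,c)$. The total is thus at most $CB^3$.

Otherwise we discard the splitting conditions. By cyclic symmetry, the order is $a\to x\to y\to b$, $b\to x\to y\to c$ and $c\to y\to x\to a$. The sums over $a$ and $c$ each give at most $CB$, and the sum over $b$ gives $GG(y,x)$. By Lemma~\ref{l.cross} with $h=GG(\cdot,x)$, the contribution is at most
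$$
CB^2\sum_{x\in D}\sum_yG(x,y)^2G(y,x)\,GG(y,x)\le CB^3 .
$$

Since $\langle X\rangle^2\le\langle1\rangle\langle X^2\rangle$, we find that $\Theta\ge cB^3$ for all $z\in[e^{-1/\sigma_0},1)$. Now $(z^2B)'=2z\Theta$, so the positive function $(z^2B)^{-2}$ has derivative at most $-c$. Integrating up to $1$ gives $B\le C(1-z)^{-1/2}$. Take $z=e^{-1/m}$ for $m\ge\sigma_0$. \qed

\section{Joining at a prescribed length}\label{s.fixed}

\subsection{The construction}
Fix integers $\sigma\ge\sigma_0$ and $\ell,n,a,t\ge0$. We will attach a loop of length about $\ell$ to a loop based at $o$, so that the total length is about $n$. The attached loop begins no earlier than time $a$, and carries a mark near time $t$. Put
$$
\psi(k)=e^{-|k|/\sigma},\qquad K_L=\sum_{k\ge0}\psi(k-L)T^k\quad(L\in\Z).
$$
We have $TK_{L-1}\le K_L$ and $K_{L'}\le e^{|L-L'|/\sigma}K_L$. Thus $(K_{L-p}(\cdot,b))_p$ is regular for every $L$ and $b$.

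\begin{definition}
A triple $(i,\tau,j)$ is {\em admissible} if
$$
i\ge a,\quad i+\kappa\le\tau\le j-\kappa,\quad t\le\tau<t+\sigma,\quad \ell\le j-i-2\kappa<\ell+\sigma .
$$
It is a {\em junction} of a loop $\omega$ at $o$ of length $N\ge j$ if, in addition, $\omega_i=\omega_j$ and the functions $K_{t-i}(\cdot,\omega_\tau)$ and $K_{n-\ell-i}(\cdot,o)$ split at $\omega_i$.
\end{definition}

Note that admissible triples satisfy $\ell\le j-i<\ell+2\sigma$.

Fix an admissible triple and a vertex $x$. We claim that the loops at $x$, indexed by $[i,j]$, that meet the splitting condition have total weight at least $c_0u_{j-i-2\kappa}$, where $c_0>0$ depends only on $T$. Take any loop at $o$ of length $j-i-2\kappa$, and let $b$ be its position at time $\tau-i-\kappa$. Choose $\gamma$ by Lemma~\ref{l.supply}, with $K=K_{t-i}$ and $h'=K_{n-\ell-i}(\cdot,o)$. Travel from $x$ to $\gamma o$ in $\kappa$ steps, follow the $\gamma$-translate of the loop, and return to $x$ in $\kappa$ steps. This map is injective, because $\gamma o$ determines $\gamma$, and it costs a bounded factor in weight. The claim follows.

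Define $\theta(i,\tau,j,x)\in(0,1]$ so that its product with this total weight is exactly $c_0u_{j-i-2\kappa}$. Set
$$
Y(\omega)=\frac1\sigma\sum_{\text{junctions }(i,\tau,j)}\theta(i,\tau,j,\omega_i).
$$
Let $\langle\cdot\rangle_N$ be the weighted sum over loops at $o$ of length $N$. Summing first over $\omega_{[i,j]}$, we obtain
\begin{equation}\label{e.mean}
\langle Y\rangle_N=\frac{c_0}\sigma\sum_{\substack{(i,\tau,j)\text{ admissible}\\ j\le N}}u_{j-i-2\kappa}\,u_{N-j+i}.
\end{equation}

\subsection{The joining is almost injective}
Write
$$
W(\ell)=\sum_{k\ge0}\psi(k-\ell)v_k,\qquad O=\sum_{N\ge a}\psi(N-n+\ell)u_N .
$$

\begin{proposition}\label{p.second}
$\displaystyle\sum_N\psi(N-n)\langle Y^2\rangle_N\le C\,I(\sigma+2\kappa)\,W(\ell)\,O$.
\end{proposition}
\noindent{\bf Proof.}
By the Cauchy--Schwarz inequality in $\tau$, $Y^2$ is at most $2/\sigma$ times the number of pairs of junctions $(i,\tau,j)$ and $(i',\tau,j')$ with $i\le i'$. Write $x=\omega_i$, $y=\omega_{i'}$ and $p=i'-i$. For any admissible triple, we have
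\begin{gather}
\sum_{N\ge j}\psi(N-n)T^{N-j}=K_{n-j}\le e^2K_{n-\ell-i},\label{e.tail}\\
\sum_xT^i(o,x)K_{n-\ell-i}(x,o)\le O.\label{e.outer}
\end{gather}

\noindent{\bf Nested pairs: $j'\le j$.}
Put $q=j-j'$ and $k=j'-i'$, so that $p+q<\sigma$. For given times, the contribution is at most
$$
\sum_{x,y}T^i(o,x)T^p(x,y)T^k(y,y)T^q(y,x)K_{n-j}(x,o)\le Cu_{k+2\kappa}\,u_{p+q+2\kappa}\,O,
$$
by (\ref{e.compare}), (\ref{e.tail}) and (\ref{e.outer}). The sum over $p$ and $q$ gives at most $I(\sigma+2\kappa)$. Given $\tau$ and $k\in[\ell,\ell+2\sigma)$, there are at most $k+1$ choices of $(i',j')$, so the sum over these gives at most $CW(\ell)$. The sum over $\tau$ cancels the factor $1/\sigma$.

\noindent{\bf Crossing pairs: $j'>j$.}
Put $q=j'-j$, $d=j-\tau$ and $b=\omega_\tau$. Admissibility gives
$$
|p-q|<\sigma\quad\text{and}\quad|d+t-i-\ell|\le2\sigma .
$$
The loop visits $o,x,y,b,x,y,o$ in this order. We retain only the splitting condition at $y$. With $h_p=K_{t-i-p}(\cdot,b)$ and $h'_p=K_{n-\ell-i-p}(\cdot,o)$, the weight is at most
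$$
T^i(o,x)T^p(x,y)T^{\tau-i'}(y,b)T^d(b,x)T^q(x,y)K_{n-j'}(y,o)\,\spl(h_p,h'_p;y).
$$
By (\ref{e.tail}), $K_{n-j'}(y,o)\le e^2h'_p(y)$. Holding $i,p,q,d$ and the vertices fixed, we sum over $\tau$ using $\sum_\tau T^{\tau-i'}(y,b)\le eh_p(y)$. We then sum over $p$, $q$ and $y$ by Proposition~\ref{p.few}(3). The result is at most
$$
C\,T^i(o,x)K_{n-\ell-i}(x,o)\cdot K_{t-i}(x,b)T^d(b,x).
$$
By (\ref{e.compare}) and the constraint on $d$,
$$
\sum_bK_{t-i}(x,b)T^d(b,x)\le C\sum_{k\ge0}\psi(k+d-\ell)u_{k+d+2\kappa}.
$$
The sum over $x$ now gives at most $O$. For each $d$ there are at most $4\sigma+1$ values of $i$, which the factor $1/\sigma$ absorbs. The sum over $k$ and $d$ gives at most $CW(\ell)$. So crossing pairs contribute at most $CW(\ell)O$. \qed

\section{Steps two and three}

\noindent{\bf Proof of Proposition~\ref{p.two}.}
Let $\sigma\ge\sigma_0$. Write $I^+=I(\sigma+2\kappa)$ and $S(\ell)=\sum_{\ell\le k<\ell+\sigma}v_k$. For $\ell\ge\sigma$, use the construction of Section~\ref{s.fixed} with $n=2\ell$, $a=\lceil\ell/2\rceil$ and $t=\ell+\kappa$.

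Every triple with $a\le i\le\ell$, $t\le\tau\le t+\sigma/2$ and $j-i-2\kappa\in[\ell,\ell+\sigma)$ is admissible. If also $N-j+i\in[\ell,\ell+\sigma)$, then $j\le N$ and $|N-n|\le3\sigma$. Hence (\ref{e.mean}) gives
$$
\sum_N\psi(N-n)\langle Y\rangle_N\ge c\ell\Big(\sum_{\ell\le k<\ell+\sigma}u_k\Big)^2\ge cS(\ell)^2/\ell .
$$
The function $Y$ vanishes on loops shorter than $\ell$. Also $\sum_{N\ge\ell}\psi(N-n)u_N\le W(2\ell)/\ell$ and $O\le2W(\ell)/\ell$. The Cauchy--Schwarz inequality and Proposition~\ref{p.second} therefore yield
\begin{equation}\label{e.super}
S(\ell)^4\le CI^+W(\ell)^2W(2\ell).
\end{equation}

For $0<\eps\le1/(2\sigma)$, let $M$ be the supremum of $e^{-\eps\ell}S(\ell)$ over $\ell\in\{0,\sigma,2\sigma,\dots\}$. It is finite, since $v_k\le k+1$. For these $\ell$ we have $W(\ell)\le CMe^{\eps\ell}$, with $C$ independent of $\eps$. From (\ref{e.super}) and $S(0)\le I^+$, we obtain $M^4\le CI^+M^3$. Letting $\eps\to0$ gives $S(\ell)\le CI^+$, first for multiples of $\sigma$ and then for all $\ell$.

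The case $\sigma=\sigma_0$ shows that $v_k\le C$. Since $I(\sigma)\ge1$, this gives $I^+\le CI(\sigma)$, and it also covers the values $\sigma<\sigma_0$. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.three}.}
Let $n\ge200\sigma$ and $q=\lfloor n/(100\sigma)\rfloor$. For $1\le s\le q$, let $Y_s$ be the function $Y$ with parameters $\ell=\sigma$, $a=\lceil n/4\rceil$ and $t=a+10\sigma s$. Its admissible triples lie in $(t-3\sigma,t+4\sigma)$. These intervals are disjoint and are contained in $[a,n/2]$, so the constraint $i\ge a$ excludes nothing.

Put $w_k=c_0v_{k-2\kappa}$ if $\sigma\le k-2\kappa<2\sigma$, and $w_k=0$ otherwise. Let $|w|=\sum_kw_k$. For $N\ge n/2$ and $s\ne s'$,
$$
\langle Y_s\rangle_N=(w*u)(N),\qquad\langle Y_sY_{s'}\rangle_N=(w*w*u)(N).
$$
The first identity is (\ref{e.mean}), because each $\tau$ belongs to $k+1$ admissible triples with $j-i-2\kappa=k$. The second follows by summing over the two disjoint attached loops: by the choice of $\theta$, neither sum depends on the vertex of attachment. With $\delta$ the unit mass at zero, we deduce that
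\begin{equation}\label{e.square}
0\le\Big\langle\Big(\sum_sY_s-q|w|\Big)^2\Big\rangle_N\le q^2\big((|w|\delta-w)^{*2}*u\big)(N)+\sum_s\langle Y_s^2\rangle_N .
\end{equation}

Let $\beta$ be uniform on $[0,\sigma)$, and average (\ref{e.square}) over $N\in(n-\sigma,n]$. We have $O\le C\sigma U(n/4)$. By Proposition~\ref{p.two}, both $W(\sigma)$ and $I(\sigma+2\kappa)$ are at most $CI(\sigma)$. So Proposition~\ref{p.second} gives
$$
\big(\beta*(|w|\delta-w)^{*2}*u\big)(n)\ge-CI(\sigma)^2U(n/4)/q .
$$
Set $\Delta=\sum_kkw_k\ge c_0\sigma J(\sigma)$, and $\nu_j=\Delta^{-1}\sum_{k>j}w_k$ for $j\ge0$. Then $\nu$ is a probability vector on $[0,3\sigma]$, and $|w|\delta-w=\Delta\,\nabla\nu$. The proposition follows with $\pi_\sigma=\beta*\nu*\nu$, which does not depend on $n$. \qed

This completes the proof of Theorem~\ref{t.kernel}. Corollary~\ref{c.walk} is the case $V=H$ and $A(x,y)=\mu(x^{-1}y)$.

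\part{From loops to normal subgroups}\label{p.normal}

\section{Deriving Theorem~\ref{t.normal}}

Write $Q=\Gamma/\Lambda$, with the quotient word metric, and let $\bar g$ be the image of $g$ in $Q$. Since $\Lambda$ and $Q$ are infinite, $\Gamma$ is non-elementary.

\subsection{Some facts about hyperbolic groups}
Let $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$. Choose $\delta\ge0$ so that $(x|x')\ge\min\{(x|y),(y|x')\}-\delta$ for all $x,x',y$. We use three standard results. The first is due to Cannon \cite{Cannon}; for all three, see \cite{GH}.

\begin{enumerate}
\item There is a finite directed graph $\mathcal A$, with edges labelled by generators and every state accessible from an initial state, such that paths from the initial state spell geodesic words and represent each element of $\Gamma$ exactly once. It follows that a path from any given state is geodesic and is determined by the element it represents.
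\item For each $R$ there are $L$ and $K$ with the following property. Suppose that $|y_i|\ge L$ and $(y_i^{-1}|y_{i+1})\le R$ for all $i$. Then every geodesic from $e$ to $y_1\cdots y_m$ passes, in order, within distance $K$ of the partial products $y_1\cdots y_i$.
\item The infinite normal subgroup $\Lambda$ contains three elements of infinite order whose pairs of fixed points in $\partial\Gamma$ are disjoint.
\end{enumerate}

Let $b_1,b_2,b_3$ be positive powers of the elements in (3). There is $R$, independent of the powers, such that $(b_i|b_j)$ and $(b_i^{-1}|b_j^{-1})$ are at most $R-\delta$ for $i\ne j$. Take $L$ and $K$ from (2), and choose the powers so that $|b_i|\ge L$.

Given $x,y\in\Gamma$, at most one $i$ has $(x^{-1}|b_i)>R$, and at most one has $(b_i^{-1}|y)>R$. So some $b_i$ satisfies neither inequality. We call it a {\em connector} from $x$ to $y$. Connectors of this kind are a standard device; see for example \cite{AL}.

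\subsection{Locating elements of $\Lambda$ in large components}
Form a directed graph on pairs $(\alpha,q)$, where $\alpha$ is a state and $q\in Q$. Each edge $\alpha\to\alpha'$ of $\mathcal A$ with label $s$ gives edges $(\alpha,q)\to(\alpha',q\bar s)$. The group $Q$ acts freely on the left. This graph need not be strongly connected, so we must select suitable components.

Let $Z$ be the finite set of vertices $(\alpha,q)$ with $|q|\le K$. Call a strongly connected component {\em dense} if each element of $Q$ is within distance $K$ of the second coordinate of one of its vertices.

\begin{lemma}\label{l.dense}
Let $g\in\Lambda$ with $|g|\ge L$. Some dense component contains a path between two vertices of $Z$ that represents $w^{-1}gw'$, where $|w|,|w'|\le K$.
\end{lemma}
\noindent{\bf Proof.}
Let $\cK_1,\dots,\cK_r$ be the components that meet $Z$ and are not dense. Choose $x_i\in\Gamma$ with $\bar x_i$ at distance more than $K$ from all second coordinates in $\cK_i$. As $\Lambda$ is infinite, we may take $|x_i|\ge L$.

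Repeat the list $g,x_1,x_1^{-1},\dots,x_r,x_r^{-1}$ a total of $|Z|+1$ times, and insert a connector between each two consecutive terms. Fact (2) applies to the resulting sequence. Take the path in $\mathcal A$ that represents its product, and lift it starting from second coordinate $e$.

Connectors lie in $\Lambda$. So the partial products just before and just after each occurrence of $g$ project to $e$, and the lifted path is in $Z$ at the corresponding times given by fact (2). The partial product just after $x_i$ projects to $\bar x_i$.

Two of the repetitions begin at the same vertex of $Z$. The part of the lifted path between them is closed, and so lies in one component. It passes within $K$ of every $\bar x_i$, so this component is none of the $\cK_i$ and is therefore dense. The segment corresponding to the first occurrence of $g$ in this part is the required path. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{t.normal}.}
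Let $\cK$ be a dense component meeting $Z$. Fix a vertex $o_\cK$ in it, let $A_\cK$ be its adjacency matrix, and let $H\le Q$ be its stabilizer. Two vertices of $\cK$ with the same state differ by a translation, which must preserve $\cK$. Thus $H$ has finitely many orbits on $\cK$. By density, $H$ has finite index in $Q$. It is therefore finitely generated and not small, and $A_\cK$ is an $H$-periodic kernel.

Distinct loops of length $k$ at $o_\cK$ represent distinct elements of $\Lambda$ of length $k$. So the growth rate of $A_\cK$ is at most $\lambda$, and Theorem~\ref{t.kernel} gives
$$
A_\cK^k(o_\cK,o_\cK)\le Ck^{-3/2}\lambda^k .
$$

The path in Lemma~\ref{l.dense} has length within $2K$ of $|g|$, and it determines $g$ up to boundedly many choices. Extend it to a loop at $o_\cK$ using fixed paths to and from the vertices of $Z\cap\cK$. For large $n$, we obtain
$$
\#\{g\in\Lambda:|g|=n\}\le C\sum_{\cK}\ \sum_{|k-n|\le C}A_\cK^k(o_\cK,o_\cK)\le Cn^{-3/2}\lambda^n,
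$$
where $\cK$ runs over the finitely many dense components meeting $Z$. Since $\Lambda$ is infinite, this bound forces $\lambda>1$. Summing over lengths up to $n$ completes the proof. \qed

\end{document}
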